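# Nested Averaging: High-order Rates from Gradients in Convex Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much of the benefit of high-order smoothness in convex optimization can be obtained from gradients. Let the $p$-th derivative of a convex function be $\nu$-Hölder continuous, where $p\ge2$, and put $q=p+\nu$.

In Euclidean space, the complexity $\varepsilon^{-1/q}$ of the accelerated tensor method is attained, up to a subpolynomial factor, by a gradient method that evaluates higher derivatives only $O(\log\log(1/\varepsilon))$ times. If one such evaluation costs as much as $w$ gradients, the optimal deterministic cost of making the function residual or the gradient norm at most $\varepsilon$ is $w+w^{(q-2)/(3q-2)}\varepsilon^{-2/(3q-2)}$, up to a factor $w^{o(1)}$.

In $\ell_r$ with $r>2$, general smooth convex functions cannot be minimized at the accelerated rate $T^{-2}$. We show that a Lipschitz Hessian restores the rate $T^{-2+o(1)}$, for a method that never evaluates a Hessian. This includes $\ell_\infty$ and the spectral norm, with polylogarithmic dependence on the dimension. More generally, the optimal exponent of deterministic gradient methods on $\ell_r$ balls is $\min\{2,\,q-1+q/r\}$. All the upper bounds come from one framework, which we call nested averaging.

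## 1. Introduction

We study the problem
$$f^*=\min_{x\in X}f(x),\tag{1.1}$$
where $X$ is $\mathbb R^n$ or a compact convex subset of it. The function $f:\mathbb R^n\to\mathbb R$ is convex and satisfies
$$\|\nabla^pf(x)-\nabla^pf(y)\|\le L\|x-y\|^\nu\qquad\forall x,y\in\mathbb R^n,\tag{1.2}$$
with $p\ge2$ and $0<\nu\le1$. We write $q=p+\nu$. A *gradient query* returns $f(x)$ and $\nabla f(x)$. A *tensor query* returns all derivatives at $x$ up to order $p$.

For unconstrained Euclidean problems, the number of tensor queries needed is well understood. Let $D$ bound the distance from the starting point to a minimizer, and put
$$\Theta=LD^q/\varepsilon\ \text{ for the goal } f(\hat x)-f^*\le\varepsilon,\qquad \Theta=LD^{q-1}/\varepsilon\ \text{ for the goal }\|\nabla f(\hat x)\|\le\varepsilon.\tag{1.3}$$
For the first goal, accelerated tensor methods need $O(\Theta^{1/q})$ queries [17, 18, 9]. Refinements of the Monteiro–Svaiter scheme [16] need $O(\Theta^{2/(3q-2)})$ queries [3, 14], which is optimal [1, 9]. Ji and Lan [12], building on [15], used accumulative regularization to carry bounds of this kind over to the gradient norm.

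These methods evaluate higher derivatives in every iteration. Nesterov [19] replaced the third derivative by gradients, but each iteration still needs a new Hessian. Doikov, Chayti and Jaggi [6] proposed to reuse Hessians and to charge $w$ gradients for each one. After progress in [4], Zhang, Chen, Liu and Zhang [25] showed that for $q=3$ the optimal cost of a small residual is $w+w^{1/7}\Theta^{2/7}$, up to logarithms. Their method uses the stored Hessian as a Euclidean preconditioner. A stored Taylor polynomial of high degree defines no such preconditioner.

Non-Euclidean problems show a related gap. On an $\ell_r$ ball with $r>2$ and large dimension, the best rate for functions with a Lipschitz gradient is $T^{-1-2/r}$ after $T$ queries, up to logarithms [10]. In particular, there is no acceleration on the cube. Under (1.2), tensor methods attain $T^{-(q-1+q/r)}$ [5]. Adaptive gradient methods accelerate when a single suitably bounded quadratic form dominates all Hessians of $f$ [7, 13, 24], but high-order smoothness does not supply such a form. For example, every derivative of $\log\sum_ie^{x_i}$ is bounded in $\ell_\infty$ independently of $n$, while a matrix that dominates all its Hessians has trace at least $n/4$.

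Both gaps lead to the same question: must one evaluate high-order derivatives in order to profit from high-order smoothness? We answer it with a framework called *nested averaging* (NA).

First, we prove a general estimate for NA (Proposition 2.3). The error of an accelerated gradient method is a sum of curvature terms, each taken at a different point along an increment $d_i$. NA replaces this sum by one second difference of $f$, taken at the starting point along the random sum $\sum_i\pm d_i$, plus Taylor remainders. It uses only gradients, and the estimate holds in every norm.

Second, we restore acceleration in non-Euclidean norms (Theorem 3.1 and Corollary 3.4). Suppose that $\nabla f$ is also $L_2$-Lipschitz and that $X$ has diameter $D$, in an $\ell_r$ or Schatten-$r$ norm with $2\le r\le\infty$. Then $T$ gradient queries give
$$f(\hat x)-f^*\le T^{o(1)}\left(\frac{L_2(\beta D)^2}{T^2}+\frac{L(\beta D)^q}{T^{\min\{q,\;q-1+q/r\}}}\right),\qquad\beta=O(\min\{r,\log 2n\}).$$
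Thus a Lipschitz Hessian improves the rate on the cube from $T^{-1}$ to $T^{-2+o(1)}$.

Third, in Euclidean space and for every $q>2$, we reach residual $\varepsilon$ with $\Theta^{1/q+o(1)}$ gradient queries and $O(\log\log\Theta)$ tensor queries (Theorem 4.2). If a tensor query costs $w$ gradient queries, we reach either goal in (1.3) at total cost
$$w^{o(1)}\Big(w+w^{\frac{q-2}{3q-2}}\,\Theta^{\frac2{3q-2}}\Big)\tag{1.4}$$
(Theorem 5.2). Optimal tensor methods cost $w\,\Theta^{2/(3q-2)}$. In (1.4) the power of $w$ that multiplies the accuracy term stays below $1/3$ at every order.

Fourth, we prove that these exponents are optimal for deterministic methods (Theorems 6.1 and 6.2).

The closest earlier work is [25]. It treats the Euclidean residual for $q=3$, and in that case its logarithmic overhead is smaller than ours. Averaging the objective along a ray with geometric weights, the outer proximal loop of Section 5, and the block chain of Section 6 all appear there for $q=3$. The new ingredients here are the nesting of the averaging over all time scales, the comparison with a random sum, and a method that controls this sum in the geometry of an arbitrary convex polynomial. Our methods take the problem constants as input, and we count queries rather than arithmetic operations.

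Section 2 develops NA. Section 3 applies it in non-Euclidean norms, and Section 4 applies it with stored tensors. Section 5 treats the gradient norm and the cost (1.4). Section 6 contains the lower bounds.

### 1.1. Notation and terminology

Constants $C,c>0$ and those hidden in $O(\cdot)$ depend only on $p$ and $\nu$. For $T\ge1$, the symbol $T^{o(1)}$ denotes a factor at most $C\exp(C\sqrt{\log T}\log\log 3T)$. In upper bounds we assume $\Theta\ge3$, decreasing $\varepsilon$ if necessary. Derivatives are measured in the multilinear operator norm.

For a differentiable convex function $G$, put
$$B_G(x,y)=G(x)-G(y)-\langle\nabla G(y),x-y\rangle,\qquad J^G_v(h)=G(v+h)+G(v-h)-2G(v).$$
We abbreviate $J^f_y$ to $J_y$. The function $J_v^G$ is even, convex and nonnegative, and it vanishes at $0$. Moreover,
$$B_G(v+h,v)\le J^G_v(h)\le\lambda^{-1}J^G_v(\lambda h)\qquad(\lambda\ge1).\tag{1.5}$$

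Let $\Omega_y(h)$ be the Taylor polynomial of degree $p$ of $f(y+h)$. By (1.2),
$$|f(y+h)-\Omega_y(h)|\le\tfrac L2\|h\|^q,\qquad\|\nabla^jf(y+h)-\nabla^j\Omega_y(h)\|\le L\|h\|^{q-j}\quad(j=1,2).\tag{1.6}$$
Hence the even polynomial $P_y(h)=\Omega_y(h)+\Omega_y(-h)-2f(y)$ satisfies
$$|J_y(h)-P_y(h)|\le L\|h\|^q.\tag{1.7}$$

## 2. The Nested Averaging Framework

In this section the norm is arbitrary. Fix a compact convex set $Q$, a point $x_0\in Q$, and a minimizer $u$ of $f$ on $Q$.

As in the game-theoretic view of acceleration [23], the search points come from an online algorithm. A *learner* is a deterministic rule that starts at $z_0=x_0$ and, in round $i=1,\dots,N$, first receives a vector $g_i$ and then returns $z_i\in Q$. For a set $W$ of rounds, define
$$d_i=z_i-z_{i-1},\qquad S_W=\sum_{i\in W}\xi_id_i,\qquad \mathrm{Reg}_W=\sum_{i\in W}\langle g_i,z_i-u\rangle,$$
where the $\xi_i$ are independent uniform signs. We omit $W$ when it contains all rounds. The signs are never sampled, and all our methods are deterministic.

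We work with the perspective function
$$F(x,a)=a\,[f(x/a)-f(u)],\qquad a>0,$$
which is convex, and with the cone $\mathcal K=\{(az,a):a\ge0,\ z\in Q\}$. The last coordinate of a vector is its *mass*, and we identify $h\in\mathbb R^n$ with $(h,0)$. At $Y=(ay,a)$ we have $\nabla_xF(Y)=\nabla f(y)$ and
$$\langle\nabla F(Y),(u,1)\rangle=f(y)+\langle\nabla f(y),u-y\rangle-f(u)\le0,\qquad J^F_Y(h)=aJ_y(h/a).\tag{2.1}$$

The method has an integer depth $s\ge2$, which determines the parameters
$$b=2^s,\qquad N=b^s,\qquad K=(2p+3)s^2,\qquad\kappa=(K+1)^2,\qquad A_1=\big(\tfrac{b+1}2\big)^s.$$
Let $t$ be a random variable that equals $k$ with probability $\pi_k$, where
$$\pi_k=2^{-k-1}\quad(0\le k\le K-1),\qquad\pi_{K+1}=2^{-K}.$$
Then $\mathbb Et=1$. The *ray average* of a function $G$ is $\bar G(v)=\mathbb E\,G(tv)$.

> **Algorithm 1. Nested averaging**
>
> **Input:** $x_0\in Q$, a depth $s$, a number $\theta\in(0,1]$, and a learner.
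>
> 1. Set $A_0=\theta A_1$ and $Y_0=(A_0x_0,A_0)$.
> 2. Compute $v=\mathrm{Run}(s,\,F(Y_0+\cdot),\,1/A_0)$.
> 3. Return the point $\hat x$ defined by $Y_0+v=(A_0+A_1)(\hat x,1)$.
>
> **Procedure** $\mathrm{Run}(\ell,G,m)$:
>
> - If $\ell=0$, let $i$ be the next round. Send $g_i=m\nabla_x\bar G(z_{i-1},1)$ to the learner and return $(z_i,1)$.
> - If $\ell\ge1$, set $v_0=0$ and compute, for $j=1,\dots,b$,
> $$v_j=v_{j-1}+\mathrm{Run}\big(\ell-1,\ \bar G(v_{j-1}+\cdot),\ m\tfrac{b-j+1}b\big).$$
> Return $\frac1b\sum_{j=1}^bv_j$.

A call at level $\ell$ returns a vector in $\mathcal K$ of mass $(\frac{b+1}2)^\ell\le b^\ell$. Hence $\hat x$ is well defined and lies in $Q$. The call uses $b^\ell$ consecutive rounds, which we call its *window*.

By downward induction on $\ell$, the function passed to a call at level $\ell$ has the form
$$G(v)=\mathbb E\,F(Y+\tau v),\quad Y\in Y_0+\mathcal K,\quad0\le\tau\le(K+1)^{s-\ell},\quad\mathbb E\tau=1.\tag{2.2}$$
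Here $(Y,\tau)$ takes at most $(K+1)^{s-\ell}$ values, and the mean mass of $Y$ is at most $A_0+N-b^\ell$. Indeed, passing to the $j$-th subcall replaces $(Y,\tau)$ by $(Y+\tau tv_{j-1},\tau t)$, with $t$ independent of $(Y,\tau)$. It follows that Algorithm 1 makes at most $N(K+1)^{s+1}=N^{1+o(1)}$ gradient queries, all in $Q$.

The analysis rests on two lemmas. The first moves curvature from a point $v$ back to the origin. The price is the Jensen gap $\gamma(v)=\bar G(v)-G(v)\ge0$, which the algorithm recovers when it passes from $\bar G$ back to $G$.

**Lemma 2.1.** *Let $G$ be as in (2.2), $v\in\mathcal K$ and $h\in\mathbb R^n$. Then*
$$J^{\bar G}_v(h)\le J^G_0(\kappa h)+4\gamma(v)+2^{-K}J^G_{(K+1)v}\big((K+1)h\big),\tag{2.3}$$
$$B_{\bar G}(0,v)\ge\gamma(v)/K.\tag{2.4}$$

*Proof.* Since $\mathbb Et=1$, adding an affine function to $G$ changes none of these quantities. We may therefore assume that $G\ge0$ and $G(v)=0$. Put $\varphi(k)=G(kv)$, so that $\gamma(v)=\sum_k\pi_k\varphi(k)$.

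We have $J_v^{\bar G}(h)=\sum_k\pi_kJ^G_{kv}(kh)$. The term $k=0$ vanishes, and the term $k=K+1$ is the last term of (2.3). For $1\le k\le K-1$, let $k'$ be the next value in the support of $t$, and let $\zeta=1-k/k'$. Then $\pi_k\le2\pi_{k'}$ and $k/\zeta\le k(k+1)\le\kappa$. Since
$$kv\pm kh=(1-\zeta)\,k'v+\zeta\,(\pm kh/\zeta),$$
convexity gives
$$J^G_{kv}(kh)\le G(kv+kh)+G(kv-kh)\le2\varphi(k')+2\varphi(0)+J_0^G(\kappa h).$$
Multiply by $\pi_k$ and sum. These weights add up to at most $\frac12=\pi_0$, which gives (2.3).

Next, $B_{\bar G}(0,v)=\sum_{k\ge1}\pi_k[\varphi(0)-\varphi(k)+k\varphi'(k)]$. We have $\varphi(1)=\varphi'(1)=0$. For $k\ge2$, convexity gives $\varphi'(k)\ge\varphi(k)/(k-1)$. Thus each bracket is at least $\varphi(0)+\varphi(k)/K$, and (2.4) follows. ∎

The second lemma merges the curvature terms of several windows into one. Its leading constant does not depend on the number of windows. The proof uses symmetrization and Markov's inequality, as in the polynomial method for Boolean functions [20].

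**Lemma 2.2.** *Let $J\ge0$ be convex with $J(0)=0$, and suppose that $|J(h)-P(h)|\le L'\|h\|^q$ for a polynomial $P$ of degree at most $p$. Let $X_1,\dots,X_b$ be independent, centered, finitely valued random vectors with sum $X$. Then*
$$\sum_j\mathbb EJ(X_j)\le2p^2\big(\mathbb EJ(X)+L'\,\mathbb E\|X\|^q\big)+L'\sum_j\mathbb E\|X_j\|^q.$$

*Proof.* Let $\chi_1,\dots,\chi_b$ be independent Bernoulli variables of mean $\lambda$, independent of the $X_j$. Put $\phi(\lambda)=\mathbb EP(\sum_j\chi_jX_j)$. Every monomial involves at most $p$ distinct $\chi_j$, so $\phi$ is a polynomial of degree at most $p$. Since $P(0)=0$, we have $\phi'(0)=\sum_j\mathbb EP(X_j)$.

The function $|P|$ is bounded by the convex function $J+L'\|\cdot\|^q$. By Jensen's inequality, $|\phi|\le\mathbb EJ(X)+L'\mathbb E\|X\|^q$ on $[0,1]$. Markov's inequality for polynomials gives $|\phi'(0)|\le2p^2\max_{[0,1]}|\phi|$. Finally, $J(X_j)\le P(X_j)+L'\|X_j\|^q$. ∎

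To state the main estimate, set
$$\mu=4bK(2p^2)^s,\qquad\rho=\kappa^{s+1}\mu/A_1,\qquad\Gamma=\max_{y\in Q}J_{x_0}\big(2(y-x_0)\big).$$
Since $N=2^{s^2}$ and $1\le N\rho\le2^{O(s\log s)}$, we have $N^{-1}\le\rho\le N^{-1+o(1)}$.

**Proposition 2.3.** *Let $\sigma=\rho/\theta$. For every learner, the output of Algorithm 1 satisfies*
$$f(\hat x)-f(u)\le\theta\Big[f(x_0)-f(u)+\mathrm{Reg}+\mathbb EJ_{x_0}(\sigma S)+L\sum_W\mathbb E\|\sigma S_W\|^q\Big]+N^{-2p-1}\Gamma,\tag{2.5}$$
*where the sum runs over the windows of all calls.*

*Proof.* For $-1\le\ell\le s$, put $\lambda_\ell=\kappa^{\ell+1}\mu$, so that $\lambda_s=\sigma A_0$. For $0\le\ell\le s$, put $\alpha_\ell=(2p^2)^\ell/\mu\le1/(4bK)$. Also define
$$e_W=A_0L\,\mathbb E\|\sigma S_W\|^q,\qquad\eta=2^{-K}\big[2KN\Gamma+A_0\,\mathbb EJ_{x_0}(\sigma S)\big].$$

*Step 1: the last term of (2.3).* Let $\tilde f(h)=B_f(x_0+h,x_0)\ge0$. For $y\in Q$, convexity gives
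$$J_y(h)\le\tilde f(y-x_0+h)+\tilde f(y-x_0-h)\le\Gamma+\tfrac12J_{x_0}(2h).$$
By (2.1) and (1.5), every $Y'\in\mathcal K$ of mass $a\ge A_0$ therefore satisfies
$$J^F_{Y'}(h)\le a\Gamma+A_0J_{x_0}(2h/A_0).$$

Consider a call at level $\ell$ and a vector $v\in\mathcal K$ of mass at most $b^\ell$. Apply the last bound to $Y'=Y+\tau(K+1)v$, whose mean mass is at most $(K+2)N\le2KN$. We have $2\tau(K+1)\lambda_{\ell-1}\le\lambda_s$. Also, $\mathbb EJ_{x_0}(\sigma S_W)\le\mathbb EJ_{x_0}(\sigma S)$ for every set $W$ of rounds, by Jensen's inequality. Hence (2.3) yields
$$\mathbb EJ_v^{\bar G}(\lambda_{\ell-1}S_W)\le\mathbb EJ_0^G(\lambda_\ell S_W)+4\gamma(v)+\eta.\tag{2.6}$$

*Step 2: the inductive claim.* We show that a call $\mathrm{Run}(\ell,G,m)$ with window $W$ and output $v$ satisfies
$$G(v)\le G(0)+\tfrac1m\mathrm{Reg}_W+\alpha_\ell\,\mathbb EJ^G_0(\lambda_\ell S_W)+E_W.\tag{2.7}$$
Here $E_W=\alpha_0\eta$ at level $0$. At a higher level, with subwindows $W_1,\dots,W_b$,
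$$E_W=\alpha_\ell e_W+\sum_j\big(E_{W_j}+\alpha_{\ell-1}\eta+\alpha_{\ell-1}e_{W_j}\big).$$

Let $\ell=0$ and $W=\{i\}$. Put $Z=(z_{i-1},1)$, so that $v=Z+d_i$. By Jensen's inequality and (1.5),
$$G(v)\le\bar G(v)\le G(0)-B_{\bar G}(0,Z)+\langle\nabla\bar G(Z),v\rangle+\mu^{-1}J_Z^{\bar G}(\mu d_i).$$
By (2.1) and (2.2), $\langle\nabla\bar G(Z),(u,1)\rangle\le0$. So the inner product above is at most $\frac1m\langle g_i,z_i-u\rangle$. Bound the last term by (2.6), using $\lambda_{-1}=\mu$. The resulting term $4\gamma(Z)/\mu$ is at most $B_{\bar G}(0,Z)$ by (2.4). This proves (2.7) at level $0$.

Now let $\ell\ge1$. The claim for the $j$-th subcall, followed by (2.6), gives
$$\bar G(v_j)\le\bar G(v_{j-1})+\frac{b\,\mathrm{Reg}_{W_j}}{m(b-j+1)}+\alpha_{\ell-1}\big[\mathbb EJ_0^G(\lambda_\ell S_{W_j})+4\gamma(v_{j-1})+\eta\big]+E_{W_j}.$$
Sum these inequalities up to each index, and average the $b$ resulting bounds. The $j$-th inequality receives the weight $(b-j+1)/b\le1$. Since $4\alpha_{\ell-1}\le1/b$ and $\gamma(v_0)=0$, we obtain
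$$\frac1b\sum_j\bar G(v_j)\le G(0)+\tfrac1m\mathrm{Reg}_W+\frac1b\sum_j\gamma(v_j)+\sum_j\Big(\alpha_{\ell-1}\big[\mathbb EJ_0^G(\lambda_\ell S_{W_j})+\eta\big]+E_{W_j}\Big).$$
By convexity, $G(v)\le\frac1b\sum_j[\bar G(v_j)-\gamma(v_j)]$, so the Jensen gaps cancel.

By (1.7), (2.1) and (2.2), the function $h\mapsto J_0^G(\lambda_\ell h)$ differs from a polynomial of degree at most $p$ by at most $A_0L\|\sigma h\|^q$. Lemma 2.2 therefore gives
$$\alpha_{\ell-1}\sum_j\mathbb EJ_0^G(\lambda_\ell S_{W_j})\le\alpha_\ell\big[\mathbb EJ_0^G(\lambda_\ell S_W)+e_W\big]+\alpha_{\ell-1}\sum_je_{W_j}.$$
This completes the proof of (2.7).

*Step 3: the outermost call.* When its error term $E$ is expanded, $\eta$ occurs at most $3N$ times and each $e_W$ at most twice. Every coefficient is at most $1/(4bK)$. Since $2^{-K}=N^{-2p-3}$,
$$E\le N^{-2p-1}\Gamma+\tfrac12A_0\,\mathbb EJ_{x_0}(\sigma S)+\sum_We_W.$$
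For this call, $1/m=A_0$, $\alpha_s\le\frac12$ and $J_0^G(\lambda_sS)=A_0J_{x_0}(\sigma S)$. Moreover,
$$G(0)=A_0[f(x_0)-f(u)],\qquad G(v)\ge A_1[f(\hat x)-f(u)].$$
Dividing (2.7) by $A_1\ge1$ gives (2.5). ∎

The sum over windows is controlled by the cotype of the norm. Suppose that, for some $r\in[2,\infty]$ and all finite families of vectors,
$$\Big(\sum_j\|h_j\|^r\Big)^{1/r}\le\Big(\mathbb E\Big\|\sum_j\xi_jh_j\Big\|^2\Big)^{1/2}.\tag{2.8}$$
This holds with $r=\infty$ in every norm and with $r=2$ in a Euclidean norm. By interpolation between these two cases, it holds in the $\ell_r$ and Schatten-$r$ norms.

There are $s+1$ levels, and the windows of each level partition the rounds into at most $N$ sets. The corresponding $S_W$ are independent and symmetric. Hölder's inequality, (2.8) and Jensen's inequality thus give
$$\sum_W\mathbb E\|S_W\|^q\le(s+1)\,N^{(1-q/r)_+}\,\mathbb E\|S\|^q.\tag{2.9}$$
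It remains to find learners that keep both $\mathrm{Reg}$ and $S$ small.

## 3. Accelerated Gradient Methods in Non-Euclidean Norms

In this section $X=Q$ has diameter $D$, and in addition to (1.2) we assume that $\|\nabla^2f(x)\|\le L_2$ for all $x$. Only gradient queries are used. We require the following property of the domain.

**Assumption 1.** There is $\beta\ge1$ such that, for every $x_0\in Q$, every $N$ and every $\delta>0$, some learner guarantees
$$\mathrm{Reg}+\delta\,\frac{\mathbb E\|S\|^q}{(\beta D)^q}\le3\delta\tag{3.1}$$
for all inputs $g_1,\dots,g_N$ and all $u\in Q$.

**Theorem 3.1.** *Suppose that Assumption 1 and (2.8) hold. For every $T\ge1$, there is a deterministic method that makes at most $T$ gradient queries and returns $\hat x\in Q$ with*
$$f(\hat x)-f^*\le T^{o(1)}\left(\frac{L_2(\beta D)^2}{T^2}+\frac{L(\beta D)^q}{T^{\min\{q,\;q-1+q/r\}}}\right).$$

*Proof.* Take $\theta=\frac12$, so that $\sigma=2\rho\ge2/N$. Tune the learner with
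$$\delta=L_2(\sigma\beta D)^2+(s+1)N^{(1-q/r)_+}L(\sigma\beta D)^q.$$
We have $J_{x_0}(h)\le L_2\|h\|^2$, and $y^2\le1+y^q$ for $y\ge0$. By (2.9), the last two terms in the bracket of (2.5) add up to at most $\delta\,(1+\mathbb E\|S\|^q/(\beta D)^q)$. Also $\Gamma\le4L_2D^2\le N^2\delta$. Hence (2.5) and (3.1) give
$$f(\hat x)-f^*\le\tfrac12\,[f(x_0)-f^*]+3\delta.$$

Start from a minimizer over $Q$ of the linearization of $f$ at any point of $Q$. Its residual is at most $L_2D^2/2\le N^2\delta$. Run Algorithm 1 a total of $2s^2$ times, each time from the previous output and with a fresh learner. The final residual is at most $7\delta$.

The number of queries is at most $1+2s^2N(K+1)^{s+1}$. Choosing the largest $s$ for which this is at most $T$ gives $N=T^{1-o(1)}$ and proves the bound. If no $s\ge2$ fits, then $T\le C$ and the starting point suffices. ∎

On the cube, Assumption 1 is met by a coordinatewise rule whose step sizes shrink with the accumulated movement. Rules of this type were used in [7].

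**Lemma 3.2.** *For $Q=[0,D]^n$ with the $\ell_\infty$ norm, Assumption 1 holds with $\beta=C\log2n$ and a learner that takes $O(n)$ operations per round.*

*Proof.* By scaling, assume $D=1$. In each coordinate, let $z_i$ be the projection of $z_{i-1}-g_i/\eta_i$ onto $[0,1]$, where
$$\eta_i=\frac\delta n\exp\Big(\frac14\sum_{j<i}d_j^2\Big).$$
The projection inequality gives
$$g_i(z_i-u)\le\tfrac{\eta_i}2\big[(z_{i-1}-u)^2-(z_i-u)^2-d_i^2\big].$$
Since $d_i^2\le1$, we have $0\le\eta_{i+1}-\eta_i\le\eta_id_i^2/3$. Summing over $i$, this coordinate contributes at most
$$\tfrac12\eta_{N+1}-\tfrac32(\eta_{N+1}-\eta_1)=\tfrac32\eta_1-\eta_{N+1}$$
to the regret.

Let $V$ be the largest value of $\sum_id_i^2$ over the coordinates, and put $y=e^{V/4}/n$. Then $\mathrm{Reg}\le\frac32\delta-\delta y$. Every coordinate of $S$ is sub-Gaussian with variance proxy $V=4\log(ny)$, so
$$\mathbb E\|S\|_\infty^q\le C(V\log2n)^{q/2}\le C(\log2n)^q(1+y).$$
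These two bounds give (3.1). ∎

For a general norm, let $\beta_q$ be its UMD constant. This is the least number such that
$$\mathbb E\Big\|\sum_i\pm X_i\Big\|^q\le\beta_q^q\,\mathbb E\Big\|\sum_iX_i\Big\|^q$$
for all finite martingale difference sequences $(X_i)$ and all fixed signs. The UMD property was linked to a different form of adaptive online learning in [8].

**Lemma 3.3.** *Assumption 1 holds for every compact convex set $Q$, with $\beta=1+\beta_q$.*

*Proof.* A learner assigns a point of $Q$ to each input history. The learners thus form a product of copies of $Q$, which is compact and convex. For fixed $(g_1,\dots,g_N,u)$, the left side of (3.1) is a continuous convex function of $N$ of these coordinates.

By compactness, it suffices to satisfy finitely many of the constraints (3.1). By the minimax theorem, it then suffices to satisfy any one convex combination of them. So let $(g_1,\dots,g_N,u)$ be random with finite support, and choose
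$$z_i=\mathbb E[u\mid g_1,\dots,g_i]\in Q.$$
The expected regret is zero. The vectors $d_2,\dots,d_N$ are martingale differences whose sum has norm at most $D$, and $\|d_1\|\le D$. Hence $\mathbb E\|S\|^q\le((1+\beta_q)D)^q$, and the expected left side of (3.1) is at most $\delta$. ∎

Unlike Lemma 3.2, this argument shows only that the learner exists. That is enough for a bound on queries.

**Corollary 3.4.** *In the $\ell_r$ and Schatten-$r$ norms with $2\le r\le\infty$, Theorem 3.1 holds for every compact convex $Q$ with $\beta=O(\min\{r,\log2n\})$. In particular, if the Hessian is $L$-Lipschitz, then $T$ gradient queries give*
$$f(\hat x)-f^*\le\big(L_2\beta^2D^2+L\beta^3D^3\big)\,T^{-2+o(1)}.$$

*Proof.* For $2\le r<\infty$, the UMD constant of these spaces with exponent $r$ is $O(r)$ [2, 21]. Changing the exponent to $q$ costs a factor that depends only on $q$ [11, Theorem 4.2.3]. If $r\ge2+\log n$, the norm is within a constant factor of the one with index $2+\log n$. Now apply Lemma 3.3. ∎

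By Theorem 6.2 below, the resulting exponent $\min\{2,q-1+q/r\}$ is optimal on $\ell_r$ balls. The accelerated exponent $2$ is therefore attainable exactly when $q\ge3/(1+1/r)$.

## 4. The Accelerated Tensor Rate with Few Tensor Queries

In this section and the next, the norm is Euclidean and $X=\mathbb R^n$. We assume only convexity, (1.2) and the existence of a minimizer. The lower derivatives of $f$ may be arbitrarily large.

One tensor query at $x_0$ reveals $P_{x_0}$, and by (1.7) this determines the term $J_{x_0}$ in (2.5) up to a remainder. We therefore need a learner whose movement is small when measured by a given polynomial. Appendix A constructs one.

**Lemma 4.1.** *Let $\omega$ be an even convex polynomial of degree at most $2p$ with $\omega(0)=0$. There is an explicit learner, which minimizes one convex polynomial over $Q$ in each round, such that*
$$\mathrm{Reg}+\mathbb E\,\omega(S)\le C\,\omega(u-x_0)$$
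*for all inputs and all $u\in Q$.*

For such $\omega$, the univariate polynomial $\lambda\mapsto\omega(\lambda h)$ lies between $0$ and $\omega(h)$ on $[-1,1]$. Its coefficients are therefore at most $C\omega(h)$ in absolute value, and
$$\omega(\lambda h)\le C\lambda^{2p}\omega(h)\qquad(\lambda\ge1).\tag{4.1}$$

The constants $C_2,C_3\ge1$ in the following method are fixed in the proof of Theorem 4.2.

> **Algorithm 2. Nested averaging with a stored tensor**
>
> **Input:** a point $\bar x$, a radius $D$, and a depth $s\ge2$ with $\rho\le1$.
>
> 1. Set $\delta=sL(\rho D)^q$ and $\Delta=sLD^q$. Set $x_0=\bar x+h$, where $h$ minimizes $\Omega_{\bar x}(h)+\frac12LD^{q-2}\|h\|^2$ over $\|h\|\le D$.
> 2. While $\Delta>2C_3^q\delta$:
>    - Set $\theta=(\delta/\Delta)^{1/q}$ and $\sigma=\rho/\theta$. Make a tensor query at $x_0$, and form
>    $$\omega(h)=P_{x_0}(\sigma h)+2\Delta\big(\|h/D\|^2+\|h/D\|^{2p}\big),$$
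>    $$Q=\{y:\ \|y-\bar x\|\le D,\ \ \omega(y-x_0)\le C_2\Delta\}.$$
>    - Run Algorithm 1 with the learner of Lemma 4.1. Replace $x_0$ by its output and $\Delta$ by $C_3\theta\Delta$.
> 3. Return $x_0$.

**Theorem 4.2.** *Suppose that $\|\bar x-x^*\|\le D$ for a minimizer $x^*$, and let $\Theta=LD^q/\varepsilon$. For a suitable depth $s$, Algorithm 2 returns a point with residual at most $\varepsilon$ after*
$$\Theta^{1/q+o(1)}\ \text{gradient queries}\qquad\text{and}\qquad O(\log\log\Theta)\ \text{tensor queries}.$$

*Proof.* We show that $f(x_0)-f^*\le\Delta$ throughout. After Step 1, (1.6) gives $f(x_0)-f^*\le\frac32LD^q\le\Delta$.

Consider one pass of the loop, with $\delta\le\Delta\le sLD^q$. Then $\theta$ and $\sigma$ lie in $[\rho,1]$, and
$$sL(\sigma D)^q=\Delta.\tag{4.2}$$
By convexity of $f$ and (1.6), the Hessian of $h\mapsto P_{x_0}(\sigma h)$ is at least $-2L\sigma^q\|h\|^{q-2}I$. The Hessian of the other part of $\omega$ is at least $4\Delta D^{-2}(1+\|h/D\|^{2p-2})I$. Since $2\le q\le2p$, (4.2) shows that $\omega$ is convex. In the same way, (1.7) and $2s\ge s+2$ give
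$$\omega(h)\ge J_{x_0}(\sigma h)+(s+1)L\|\sigma h\|^q.\tag{4.3}$$

Next we check that $x^*\in Q$. On the segment from $x_0$ to $x^*$, which has length at most $2D$, the values of $f$ lie in $[f(x_0)-\Delta,f(x_0)]$. By (1.6) and (4.2), the univariate polynomial
$$\lambda\mapsto\Omega_{x_0}\big(\lambda\sigma(x^*-x_0)\big)-f(x_0)$$
is at most $(1+2^q)\Delta$ in absolute value on $[0,1]$. Its degree is at most $p$, so it is at most $C\Delta$ in absolute value at $\lambda=-1$. Hence $\omega(x^*-x_0)\le C_2\Delta$ for a suitable $C_2$.

Apply Proposition 2.3 with $u=x^*$. By (2.9) with $r=2$, (4.3) and Lemma 4.1, the bracket in (2.5) is at most
$$\Delta+\mathrm{Reg}+\mathbb E\omega(S)\le C\Delta.$$
By (4.3), (4.1) and $\sigma\ge1/N$,
$$\Gamma\le\max_{y\in Q}\omega\big(2(y-x_0)/\sigma\big)\le CN^{2p}\Delta.$$
Since $\theta\ge1/N$, the new residual is at most $C_3\theta\Delta$ for a suitable $C_3$.

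Each pass raises the ratio $\Delta/(C_3^q\delta)$ to the power $1-1/q$. In particular, $\delta\le\Delta\le sLD^q$ is preserved. The ratio starts at no more than $N^q$, so there are $O(\log\log N)$ passes, and the final residual is at most $2C_3^q\delta$. Choose the least $s\ge2$ with $\rho\le1$ and $2C_3^q\delta\le\varepsilon$. Then $N\le\Theta^{1/q+o(1)}$, which gives the stated counts. ∎

We record two features of the method.

**(i) The derivatives used.** The loop needs only the derivatives of even order at $x_0$. With a Lipschitz third derivative, for example, the complexity $\Theta^{1/4+o(1)}$ needs one third derivative and $O(\log\log\Theta)$ Hessians.

**(ii) The radius.** The query bounds depend only on the inputs. If $D$ is too small, the method is still well defined and stops within the same bounds.

## 5. Gradient Minimization and the Optimal Trade-off

We now pass to the gradient norm and then allow more tensor queries in exchange for fewer gradients.

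The *tensor step* at $y$ is the point $y+h$, where $h$ minimizes $\Omega_y(h)+\frac{2L}q\|h\|^q$. This function is coercive, and it is convex by (1.6); compare [18]. Stationarity and (1.6) give $\|\nabla f(y+h)+2L\|h\|^{q-2}h\|\le L\|h\|^{q-1}$. Therefore
$$\|\nabla f(y+h)\|\le3L\|h\|^{q-1},\qquad\langle\nabla f(y+h),h\rangle\le-L\|h\|^q,\qquad\|h\|\le3\|y-x^*\|.\tag{5.1}$$
The third inequality follows from the first two and $\langle\nabla f(y+h),y+h-x^*\rangle\ge0$.

### 5.1. From the residual to the gradient norm

The next lemma is the accumulative regularization of [15, 12]. We use quadratic regularizers, because they do not change the constant in (1.2).

**Lemma 5.1.** *Let $\Theta=LD^{q-1}/\varepsilon$ and $k=\lceil\log_2(2\cdot3^q\Theta)\rceil$. A point with $\|\nabla f(\hat x)\|\le\varepsilon$ can be found by solving $k$ residual problems and taking one tensor step. The $j$-th problem satisfies (1.2), and its parameter in (1.3) is at most $2^{10-j}\Theta$.*

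*Proof.* Let $x_0$ be the starting point and $f_0=f$. Put
$$r_j=4^{-j}D,\qquad\sigma_j=\frac{2^{-j}\varepsilon}{8r_{j-1}},\qquad f_j=f_{j-1}+\frac{\sigma_j}2\|\cdot-x_{j-1}\|^2.$$
Starting from $x_{j-1}$, compute a point $x_j$ whose residual for $f_j$ is at most $\sigma_jr_j^2/2$. Let $x_j^*$ minimize $f_j$. Strong convexity gives $\|x_j-x_j^*\|\le r_j$.

Since $f_j(x_j^*)\le f_j(x_{j-1}^*)$ and $f_{j-1}(x_j^*)\ge f_{j-1}(x_{j-1}^*)$, we have
$$\|x_{j-1}-x_j^*\|\le\|x_{j-1}-x_{j-1}^*\|\le r_{j-1}.$$
The parameter of the $j$-th problem is therefore $2Lr_{j-1}^q/(\sigma_jr_j^2)\le2^{10-j}\Theta$.

Let $\hat x$ be the tensor step for $f_k$ at $x_k$. By (5.1), $\|\nabla f_k(\hat x)\|\le3^qLr_k^{q-1}\le\varepsilon/2$, and
$$\|\hat x-x_{j-1}\|\le3r_k+\sum_{i=j}^k(r_{i-1}+r_i)\le3r_{j-1}.$$
Hence $\|\nabla f(\hat x)\|\le\varepsilon/2+3\sum_j\sigma_jr_{j-1}\le\varepsilon$. ∎

Combining Lemma 5.1 with Theorem 4.2, we reach $\|\nabla f(\hat x)\|\le\varepsilon$ with
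$$\Theta^{1/q+o(1)}\ \text{gradient queries}\qquad\text{and}\qquad O(\log\Theta\,\log\log\Theta)\ \text{tensor queries}.\tag{5.2}$$
The corresponding bound of order $\Theta^{1/q}$ in [12] counts tensor queries.

### 5.2. The cost of mixed queries

**Theorem 5.2.** *Let a gradient query cost $1$ and a tensor query cost $w\ge1$. For either goal in (1.3), there is a deterministic method whose total cost is at most*
$$w^{o(1)}\Big(w+w^{\frac{q-2}{3q-2}}\,\Theta^{\frac2{3q-2}}\Big).$$

*Proof.* We use the following case of [3, Theorem 1], with error parameter $\frac12$ and movement exponent $q-1$. Let $H>0$, and suppose that for each nonoptimal $y$ we can find $x$ with
$$\big\|\nabla f(x)+H\|x-y\|^{q-2}(x-y)\big\|\le\tfrac12H\|x-y\|^{q-1}.\tag{5.3}$$
Then residual $\varepsilon$ is reached after $O(1+(HD^q/\varepsilon)^{2/(3q-2)})$ such steps, each with one further gradient query.

We take $H=L/w^q$ and show that one step costs $w^{1+o(1)}$. The vector on the left of (5.3) is $\nabla\varphi(x)$, where
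$$\varphi=f+\tfrac Hq\|\cdot-y\|^q.$$
The $p$-th derivative of $\|\cdot\|^q$ is $\nu$-Hölder with a constant depending only on $p$ and $\nu$ [22]. So $\varphi$ satisfies (1.2) with constant $CL$. Let $x_\varphi$ be its minimizer, and put $r_*=\|x_\varphi-y\|$.

*Locating $r_*$.* Let $r_0>0$ be the length of the tensor step for $f$ at $y$. Monotonicity of $\nabla f$ between that step and $x_\varphi$, together with (5.1), gives
$$Lr_0^q+Hr_*^q\le3Lr_0^{q-1}r_*+Hr_*^{q-1}r_0.$$
If $r_*\le r_0$, the right side is at most $4Lr_0^{q-1}r_*$, so $r_*\ge r_0/4$. If $r_*\ge2r_0$, then $Hr_*^{q-1}\le6Lr_0^{q-1}$. In all cases $r_0/4\le r_*\le6w^2r_0$. Thus one of the first $O(\log2w)$ radii $r=2^jr_0/4$, $j\ge0$, lies in $[r_*,2r_*]$.

*Solving the step.* For each of these radii, apply the method of (5.2) to $\varphi$, starting at $y$, with radius $r$ and gradient tolerance $H(r/8)^{q-1}$. Stop as soon as the output $x$ satisfies (5.3). Each attempt has parameter $O(w^q)$. Together they use $w^{1+o(1)}$ gradient queries and $O(\log^32w)$ tensor queries.

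The attempt with $r\in[r_*,2r_*]$ succeeds. Indeed, uniform convexity of the power function [17] gives
$$\|\nabla\varphi(x)\|\ge2^{2-q}H\|x-x_\varphi\|^{q-1}.$$
Hence $\|x-x_\varphi\|\le r/4$ and $\|x-y\|\ge r/4$, and the tolerance implies (5.3).

The cost of a small residual is therefore
$$w^{1+o(1)}\Big(1+(\Theta/w^q)^{\frac2{3q-2}}\Big),$$
which is the stated bound. For the gradient norm, sum this cost over the problems of Lemma 5.1. The terms with $2^{10-j}\Theta\ge w^q$ are bounded by a geometric series. There are $O(\log2w)$ other terms, and each costs $w^{1+o(1)}$. ∎

## 6. Lower Bounds

The bounds in this section hold for all deterministic methods, with no restriction on where they query.

### 6.1. The Euclidean trade-off

We extend the block chain of [25] to every $q>2$ and to the gradient norm.

**Theorem 6.1.** *Let $w\ge1$ be an integer. A deterministic method that reaches one of the goals in (1.3), in every dimension and for all convex $f$ satisfying (1.2) with a minimizer within distance $D$, has worst-case cost at least*
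$$c\Big(w+w^{\frac{q-2}{3q-2}}\,\Theta^{\frac2{3q-2}}\Big).$$

*Proof.* Suppose that the method starts at $0$ and has cost at most an integer $T\ge1$. Put $k=\lceil T/w\rceil$ and $m=2kw$. Split $\{1,\dots,m\}$ into consecutive blocks $I_1,\dots,I_{2k}$ of size $w$. For $x\in\mathbb R^m$, write $y_i=x_i-x_{i+1}$ with $x_{m+1}=0$, and define
$$\varphi(x)=-x_1+\frac1q\sum_{j=1}^{2k}\|y_{I_j}\|^q=\sum_{j=1}^{2k}\Big(\frac1q\|y_{I_j}\|^q-\sum_{i\in I_j}y_i\Big).$$
This function is convex. It satisfies (1.2) with a constant $C$, by [22], the Cauchy–Schwarz inequality over the blocks, and $\|y\|\le2\|x\|$.

At the minimizer, all $y_i$ equal the number $a$ defined by $a^{q-1}=w^{-(q-2)/2}$. The minimizer therefore has norm at most $R=am^{3/2}$, and each block contributes $-(1-1/q)wa$ to the minimum.

Let $n=4m$ and $f(x)=\varphi(\langle u_1,x\rangle,\dots,\langle u_m,x\rangle)$. We choose the orthonormal vectors $u_i\in\mathbb R^n$ as the method runs. At each gradient query we fix the next vector, and at each tensor query the next $w$ vectors. New vectors are orthogonal to all query points so far, including the current one. The vectors left at the end are also chosen orthogonal to the output. Every choice is made in a subspace of dimension at least $n/2$.

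The answers are consistent with the final $f$. If $i$ vectors were fixed before a query, then $y_l=0$ at the query point for all $l>i$. The value and gradient then involve only $u_1,\dots,u_{i+1}$. For a block that lies entirely beyond $i$, all derivatives of $\|y_{I_j}\|^q$ up to order $p<q$ vanish. So a tensor query involves only $u_1,\dots,u_{i+w}$.

At most $T\le kw$ vectors are fixed during the run, so the last $k$ blocks vanish at the output $\hat x$. Its residual is at least $ma/4$. Also, $y_m=0$ implies that the coordinates of $\nabla\varphi$ sum to $-1$, so $\|\nabla f(\hat x)\|\ge m^{-1/2}$. Consequently,
$$\min\Big\{\frac{f(\hat x)-f^*}{R^q},\ \frac{\|\nabla f(\hat x)\|}{R^{q-1}}\Big\}\ge\frac14\,w^{\frac{q-2}2}\,m^{-\frac{3q-2}2}.$$
Rescale the function and its argument to match $L$ and $D$. Success then requires $m\ge c\,w^{(q-2)/(3q-2)}\Theta^{2/(3q-2)}$, and $m\le4T$ when $T\ge w$.

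If $T<w$, the method makes no tensor query. Use the same construction with exponent $2$ and blocks of size $1$. It gives a quadratic, which satisfies (1.2) after multiplication by any constant. Both errors can then be made arbitrarily large, so $T\ge w$ is necessary. ∎

### 6.2. Gradient methods on $\ell_r$ balls

The second construction below follows the smoothed-maximum arguments of [10, 5]. We give it in full because we need both smoothness conditions at once.

**Theorem 6.2.** *Let $2\le r\le\infty$. For every deterministic method with $T$ gradient queries, there are $n\le8T$ and a convex function on $\ell_r^n$ with $L_2,L\le1$ whose residual over the unit ball satisfies*
$$f(\hat x)-f^*\ge\frac{c}{T^{\min\{2,\;q-1+q/r\}}\,\log^{p+1}(2T)}.$$

*Proof.* *The exponent $2$.* Use the quadratic from the last proof, with $m=2T$ and $n=8T$. Choose each $u_i$ uniformly from the unit sphere of its admissible subspace.

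Conditionally on the past, every coordinate of $u_i$ is centered and sub-Gaussian with variance proxy $2/n$. The minimizer $x^*$ is a fixed linear combination of the $u_i$, whose coefficient vector has Euclidean norm at most $m^{3/2}$. Hence
$$\mathbb E\|x^*\|_r\le n^{1/r}\,\mathbb E\|x^*\|_\infty\le R:=2m^{3/2}n^{1/r-1/2}\sqrt{\log2n}.$$
Run the method on the ball of radius $R$, and fix an outcome with $\|x^*\|_r\le R$. In the $\ell_r$ norm, $L=0$ and $L_2\le4n^{1-2/r}$. Thus $L_2R^2\le16m^3\log2n$, while the residual is at least $m/4$. Rescaling gives the lower bound $c/(T^2\log2T)$.

*The exponent $q-1+q/r$.* Let $n=T+1$, $k=p+2+\lceil\log n\rceil$ and $\chi(y)=1-(1-y)_+^{p+2}$. For $a\in\mathbb R^n$, put $M=\max_ia_i$ and
$$g(a)=M+\int_M^\infty\chi\Big(\sum_i(1+a_i-\tau)_+^k\Big)\,d\tau.$$
The integrand equals $1$ for $\tau\le M$ and $0$ for $\tau\ge M+1$. Hence $M\le g\le M+1$, and locally $g$ does not depend on any coordinate below $M-1$. We may also replace $M$ in the formula by any smaller constant and differentiate under the integral.

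Since $\chi$ is concave, the off-diagonal entries of $\nabla^2g$ are nonpositive. Its rows sum to zero, because $g(a+\lambda\mathbf 1)=g(a)+\lambda$. So $g$ is convex.

The derivatives of the integrand vanish unless $\tau\in[M,M+1]$ and the inner sum is at most $1$. In that case Hölder's inequality gives $\sum_i(1+a_i-\tau)_+^{k-j}\le n^{j/k}\le e^j$. By the chain rule, $\|\nabla^jg\|\le Ck^j$ for $1\le j\le p+1$, in $\ell_\infty$ and hence in $\ell_r$.

Treat the output as the $n$-th query. At the $j$-th query point, let $\pi(j)$ be an unused coordinate of largest absolute value, and let $\epsilon_j\in\{\pm1\}$ be its sign. With $\delta=n^{-1-1/r}/4$, define
$$f(x)=\delta\,g(a(x)),\qquad a_i(x)=\epsilon_ix_{\pi(i)}/\delta-2i.$$
At the $j$-th query point, $a_i\le a_j-2$ for all $i>j$. The answers therefore do not depend on later choices.

At the output, $f\ge-2n\delta=-\frac12n^{-1/r}$. At the point of the unit ball with $x_{\pi(i)}=-\epsilon_in^{-1/r}$, we have $f\le-n^{-1/r}$. The derivative bounds show that $L_2$ and $L$ are both at most $Ck^{p+1}\delta^{1-q}$. After dividing $f$ by this number, the residual is at least $c\,n^{-(q-1+q/r)}k^{-p-1}$. ∎

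## 7. Concluding Remarks

High-order smoothness limits how the curvature of a convex function can vary along a suitably averaged path, and gradient methods can exploit this. In Euclidean space, the rate of the accelerated tensor method of any order needs only $O(\log\log(1/\varepsilon))$ tensor queries. Theorems 5.2 and 6.1 determine what further tensor queries are worth, for both the residual and the gradient norm. In $\ell_r$ and Schatten norms, the same mechanism gives acceleration without any tensor query.

Our upper and lower bounds match in their exponents but differ by subpolynomial factors, which come from the nesting. We do not know whether these factors can be made polylogarithmic. We also leave open lower bounds for randomized methods, parameter-free versions, and the complexity when each intermediate derivative has its own price.

## Appendix A. Proof of Lemma 4.1

Translate so that $x_0=0$. Define
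$$U_y(z)=\int_0^1\omega(y+\lambda z)\,d\lambda,$$
which is a convex polynomial in $(y,z)$.

We claim that there is $C_0\ge1$, depending only on $p$, such that
$$\omega(2h)\le C_0\,\omega(h),\qquad J_y^\omega(d)\le C_0\,B_{U_y}(z+d,z)\tag{A.1}$$
for all $h,y,z,d$. The first inequality is (4.1). For the second, let
$$\phi(\lambda,\tau)=\nabla^2\omega(y+\lambda z+\tau d)[d,d].$$
This is a nonnegative polynomial in two variables of degree at most $2p$, and
$$B_{U_y}(z+d,z)=\int_0^1\!\!\int_0^\lambda(\lambda-\tau)\,|\phi(\lambda,\tau)|\,d\tau\,d\lambda,\qquad J_y^\omega(d)=\int_{-1}^1(1-|\tau|)\,\phi(0,\tau)\,d\tau.$$
On the finite-dimensional space of bivariate polynomials of degree at most $2p$, the first expression is a norm and the second is a linear functional. This proves (A.1).

The learner follows the regularized leader, with a regularizer that is smoothed by its own past increments. Let $\zeta=C_0^{-2}$, and define
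$$R_i=0\quad(i\le0),\qquad R_i=R_{i-2}+\zeta\xi_id_i\quad(i\ge1),\qquad\psi_i=\mathbb E\,[U_{R_i}+U_{R_{i-1}}].$$
Each $\psi_i$ is a convex polynomial determined by $d_1,\dots,d_i$. Jensen's inequality gives $\psi_i\ge\psi_{i-1}$ pointwise.

Put $V=\mathbb E\omega(R_N)+\mathbb E\omega(R_{N-1})$. Since $\zeta S=R_N+R_{N-1}$, convexity and (4.1) give
$$\mathbb E\omega(S)\le C_1V\tag{A.2}$$
for a constant $C_1$ that depends only on $p$. The learner plays
$$z_i\in\arg\min_{z\in Q}\big\{\langle g_1+\dots+g_i,z\rangle+C_1\psi_{i-1}(z)\big\}.$$

Let $\Psi_i$ be the minimum value. Then $\Psi_0=0$, attained at $z_0=0$. The inequality $\psi_{i-1}\ge\psi_{i-2}$ and the optimality condition for $z_{i-1}$ give
$$\Psi_i\ge\Psi_{i-1}+\langle g_i,z_i\rangle+C_1B_{\psi_{i-2}}(z_i,z_{i-1}).$$
By (A.1) and (1.5),
$$B_{\psi_{i-2}}(z_i,z_{i-1})\ge\frac1{C_0}\mathbb EJ^\omega_{R_{i-2}}(d_i)\ge\frac1{C_0\zeta}\mathbb EJ^\omega_{R_{i-2}}(\zeta d_i)=2C_0\big[\mathbb E\omega(R_i)-\mathbb E\omega(R_{i-2})\big].$$
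Summing over $i$ yields
$$\Psi_N\ge\sum_i\langle g_i,z_i\rangle+2C_0C_1V.$$

On the other hand, convexity and (A.1) give $U_y(u)\le\frac{C_0}2[\omega(u)+\omega(y)]$. Hence
$$\Psi_N\le\sum_i\langle g_i,u\rangle+C_1\psi_N(u)\le\sum_i\langle g_i,u\rangle+C_0C_1\big[\omega(u)+\tfrac12V\big].$$
Therefore $\mathrm{Reg}+C_0C_1V\le C_0C_1\,\omega(u)$, and the lemma follows from (A.2). ∎

## References

[1] Y. Arjevani, O. Shamir, R. Shiff. Oracle complexity of second-order methods for smooth convex optimization. *Math. Program.* 178 (2019).

[2] D. L. Burkholder. Boundary value problems and sharp inequalities for martingale transforms. *Ann. Probab.* 12 (1984).

[3] Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin, A. Sidford. Optimal and adaptive Monteiro–Svaiter acceleration. *NeurIPS*, 2022. arXiv:2205.15371.

[4] L. Chen, C. Liu, L. Luo, J. Zhang. Faster Newton methods for convex and nonconvex optimization in gradient complexity. *COLT*, 2026. arXiv:2501.17488.

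[5] J. P. Contreras, C. Guzmán, D. Martínez-Rubio. Non-Euclidean high-order smooth convex optimization. arXiv:2411.08987.

[6] N. Doikov, E. M. Chayti, M. Jaggi. Second-order optimization with lazy Hessians. *ICML*, 2023.

[7] A. Ene, H. L. Nguyen, A. Vladu. Adaptive gradient methods for constrained convex optimization and variational inequalities. *AAAI*, 2021.

[8] D. J. Foster, A. Rakhlin, K. Sridharan. ZigZag: a new approach to adaptive online learning. *COLT*, 2017.

[9] G. N. Grapiglia, Yu. Nesterov. Tensor methods for minimizing convex functions with Hölder continuous higher-order derivatives. *SIAM J. Optim.* 30 (2020).

[10] C. Guzmán, A. Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. *J. Complexity* 31 (2015).

[11] T. Hytönen, J. van Neerven, M. Veraar, L. Weis. *Analysis in Banach Spaces, Volume I.* Springer, 2016.

[12] Y. Ji, G. Lan. High-order accumulative regularization for gradient minimization in convex programming. arXiv:2511.03723.

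[13] D. Kovalev. SGD with adaptive preconditioning: unified analysis and momentum acceleration. arXiv:2506.23803.

[14] D. Kovalev, A. Gasnikov. The first optimal acceleration of high-order methods in smooth convex optimization. *NeurIPS*, 2022.

[15] G. Lan, Y. Ouyang, Z. Zhang. Optimal and parameter-free gradient minimization methods for convex and nonconvex optimization. *Math. Program.* (2026).

[16] R. D. C. Monteiro, B. F. Svaiter. An accelerated hybrid proximal extragradient method for convex optimization and its implications to second-order methods. *SIAM J. Optim.* 23 (2013).

[17] Yu. Nesterov. Accelerating the cubic regularization of Newton's method on convex problems. *Math. Program.* 112 (2008).

[18] Yu. Nesterov. Implementable tensor methods in unconstrained convex optimization. *Math. Program.* 186 (2021).

[19] Yu. Nesterov. Superfast second-order methods for unconstrained convex optimization. *J. Optim. Theory Appl.* 191 (2021).

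[20] N. Nisan, M. Szegedy. On the degree of Boolean functions as real polynomials. *Comput. Complexity* 4 (1994).

[21] N. Randrianantoanina. Non-commutative martingale transforms. *J. Funct. Anal.* 194 (2002).

[22] A. Rodomanov, Yu. Nesterov. Smoothness parameter of power of Euclidean norm. *J. Optim. Theory Appl.* 185 (2020).

[23] J.-K. Wang, J. Abernethy. Acceleration through optimistic no-regret dynamics. *NeurIPS*, 2018.

[24] S. Xie et al. A tale of two geometries: adaptive optimizers and non-Euclidean descent. arXiv:2511.20584.

[25] X. Zhang, L. Chen, C. Liu, J. Zhang. Near-optimal convex optimization with lazy second-order oracles. arXiv:2610.03222.
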